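# The eight-strand braid group is CAT(0)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the diagonal link of the noncrossing partition complex on eight points is CAT(1), so the braid group $B_8$ is CAT(0). This was previously known for at most seven strands. The proof counts the points where a shortest closed geodesic passes between simplices, and it uses no computer. We also show that the result does not pass to the full mapping class groups of punctured spheres.

## 1. Introduction

A group is CAT(0) if it acts properly and cocompactly by isometries on a proper CAT(0) space. Charney [C] asked whether all braid groups are CAT(0).

Let $X_n$ be the diagonal link of the orthoscheme complex of the noncrossing partition lattice $NC_n$. Brady and McCammond [BM, Lemma 5.8, Theorem 5.10, Proposition 8.3] showed that if $X_k$ is CAT(1) for $3\le k\le n$, then this orthoscheme complex and the braid group $B_n$ are CAT(0). They conjectured that this holds for every $n$ and proved it for $n\le5$. Haettel, Kielak and Schwer [HKS] proved it for $n=6$, and Jeong [J] for $n=7$. Papers from 2026 still give $n\le7$ as the known range [DR, PV].

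**Theorem A.** *The complex $X_n$ is CAT(1) for $3\le n\le 8$. Consequently the orthoscheme complex of $NC_8$ is CAT(0), and $B_8$ is a CAT(0) group.*

The case $n=8$ is new. The conjecture remains open for $n\ge9$.

Jeong shows that no chain of $NC_7$ satisfies, together with its dual, four conditions adapted from [HKS]. That statement fails for $n=8$: the partition $12|34|56|78$ and its dual satisfy all four. We therefore study a whole geodesic at once.

Suppose $n$ is least such that $X_n$ is not CAT(1). We consider two families of convex functions along a shortest closed geodesic. Each function in the first family must have at least three kinks. Each function in the second is nonnegative and vanishes on at most one arc. Comparing the two gives
$$24n\le 16n+2n(n-4),$$
which reproves all known cases. For $n=8$ equality holds. This determines enough about the geodesic to contradict its minimality.

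Several ideas come from earlier work. The polygon model of §2 is McCammond's [M]. The use of Bowditch's theory together with partitions having a single interval block comes from [HKS]. The use of arcs of length at least $\pi$ goes back to Gromov's flag criterion. Panov and Petrunin [PP] study convex functions and collisions in a similar spirit on a different space, the branched cover of $\mathbb C^n$ along the braid arrangement.

The quotient of $B_n$ by its centre has index $n+1$ in the mapping class group $\mathrm{Mod}(S_{0,n+1})$ of the punctured sphere, and it is CAT(0) when $B_n$ is. So $\mathrm{Mod}(S_{0,m})$ is virtually CAT(0) for $m\le9$. The word "virtually" cannot be removed.

**Proposition B.** *For $m\ge5$ the group $\mathrm{Mod}(S_{0,m})$ is not CAT(0). In particular, a finite extension of a CAT(0) group need not be CAT(0).*

Its short proof, in §7, is independent of the rest of the paper.

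## 2. The polygon model

The rank of $P\in NC_n$ is $n$ minus its number of blocks. A *filtration* is a nondecreasing, right-continuous family $(P_s)_{s\in\mathbb R}$ in $NC_n$ that runs from the least element to the greatest. Its *heights* are the $n-1$ values of $s$ at which the rank jumps, counted with multiplicity.

Let $Y_n$ be the set of filtrations whose heights sum to $0$. Those with values in a fixed maximal chain form a Euclidean *chamber*
$$\{v_1\le\dots\le v_{n-1},\ \textstyle\sum v_i=0\}.$$
This is the normal cone of the long diagonal of an orthoscheme. Hence $Y_n$, with its length metric, is the Euclidean cone over $X_n$. We identify $X_n$ with its unit sphere. The cone $Y_n$ is CAT(0) if and only if $X_n$ is CAT(1) [BH, II.3.14]. Note that $Y_2$ is a point and $Y_3$ is a tripod.

Let $\Delta_n$ be a regular $2n$-gon with *corners* $q\in\mathbb Z/2n$, numbered counterclockwise, and *edges* $e_q=[q,q+1]$. A *chord* is a diagonal joining corners of opposite parity. A *dissection* is a set of noncrossing chords. It cuts $\Delta_n$ into *cells*. A cell $\Pi$ has an even number $2k_\Pi\ge4$ of *sides*, each an edge or a chord.

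A side of a cell is *even* or *odd* according to the parity of its first corner in counterclockwise order. A chord is an even side of one adjacent cell, its *upper* cell, and an odd side of the other, its *lower* cell. We take the $n$ even edges as the points to be partitioned.

**Lemma 1** (compare [M]). *Points of $Y_n$ correspond to dissections with a height $v(\Pi)$ on each cell, such that $\sum(k_\Pi-1)v(\Pi)=0$ and each chord $c$ has positive weight*
$$x_c=v(\text{upper cell})-v(\text{lower cell}).$$
*The heights of the filtration are the numbers $v(\Pi)$, with multiplicities $k_\Pi-1$.*

*Proof.* Let $\mathrm{hull}(P)$ be the disjoint union of the convex hulls of the blocks of $P$. In a filtration these sets increase, so the chords in their boundaries form a dissection. Let $v(\Pi)$ be the first $s$ with $\Pi\subset\mathrm{hull}(P_s)$. A chord bounding the hull of a block is an odd side of that hull, so its weight is positive.

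Conversely, if all weights are positive, then heights increase around each corner from its even edge to its odd edge. Take the union of the even edges and the closed cells of height at most $s$. Each component is convex and contains the even edge at each of its corners, so this union is $\mathrm{hull}(P_s)$ for some $P_s\in NC_n$.

The two constructions are inverse. Finally, the hull of a block of size $k$ is a $2k$-gon, and the quantity $k-1$ is additive under dissection. ∎

Thus the points whose dissection is contained in a given one form a convex Euclidean simplicial cone, with the weights as linear coordinates.

Let $x\in Y_n$ have $d$ cells. A nearby point is obtained by dissecting these cells further. Record the mean of the heights in each cell $\Pi$, counted with multiplicity, and the heights relative to this mean. This identifies a neighbourhood of $x$ isometrically with an open subset of
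$$\mathbb R^{d-1}\times\prod_\Pi Y_{k_\Pi}.\tag{1}$$

## 3. Convex functions

For a nonempty cyclic interval $I$ of even edges, let $b_I$ be the sum of the $|I|-1$ heights of the restricted filtration $(P_s|_I)$. It is zero if $|I|$ is $1$ or $n$.

Suppose $2\le|I|\le n-1$. Each step of a maximal chain raises the rank of the restriction by $0$ or $1$. Define $\psi:Y_n\to\mathbb R^{n-1}$ by listing first the heights of the restriction and then the remaining heights, each in increasing order. On each chamber $\psi$ permutes the coordinates, so it preserves norms and lengths of curves. We have
$$b_I=-\lambda\langle\nu,\psi\rangle$$
for some $\lambda>0$ and some unit vector $\nu$ with coordinate sum $0$.

For $u\ge0$, replace $P_s$ by the partition generated by $P_s$ and $P_{s+u/\lambda}|_I$. This partition is noncrossing. Indeed, a block missing $I$ has all the blocks meeting $I$ in one of its gaps, and the new blocks meeting $I$ lie in distinct blocks of $P_{s+u/\lambda}$.

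The replacement lowers the heights of the restriction by $u/\lambda$ and leaves the other heights unchanged. Shifting the heights to have sum zero gives a map $\Phi_u:Y_n\to Y_n$. It is continuous and piecewise linear in $(u,x)$, and
$$\psi(\Phi_ux)=\psi(x)+u\nu.\tag{2}$$

**Lemma 2.** *If $Y_n$ is CAT(0), then every $b_I$ is convex.*

*Proof.* Let $p\in X_n$ be the vertex whose only nonsingleton block is $I$, so that $\psi(p)=\nu$. The Busemann function
$$B(x)=\lim_{s\to\infty}\bigl(d(x,sp)-s\bigr)$$
is convex and $1$-Lipschitz. Since $\psi$ is $1$-Lipschitz, $B\ge b_I/\lambda$, with equality on every chamber containing $p$. For large $u$ the point $\Phi_ux$ lies in such a chamber. Hence $B(x)\le B(\Phi_ux)+u=b_I(x)/\lambda$. So $b_I=\lambda B$. ∎

For an edge $e$, let $z_e$ be the height of the cell containing $e$. Put $\beta_e=z_e$ if $e$ is odd, and $\beta_e=-z_e$ if $e$ is even. Then $\beta_e=b_I$, where $I$ consists of the two neighbours of $e$ in the odd case, and of all the other even edges in the even case.

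For distinct edges $e,f$, let $[e,f]$ be the segment joining their midpoints, and put
$$\rho(e,f)=\tfrac12\Big(\sum_{c\text{ crossing }[e,f]}x_c-\beta_e-\beta_f\Big).$$

**Lemma 3.** *Let $I,I'$ be the sets of even edges in the two boundary arcs from $e$ to $f$, each arc including $e$ and $f$. Then $\rho(e,f)=b_I+b_{I'}$.*

*Proof.* Let $\epsilon$ be the number of even edges among $e,f$, and let $N_s$ be the number of blocks of $P_s$ meeting both $I$ and $I'$. Then
$$\operatorname{rk}P_s-\operatorname{rk}(P_s|_I)-\operatorname{rk}(P_s|_{I'})=N_s-\epsilon.$$
Also $N_s$ is the number of components of $[e,f]\cap\mathrm{hull}(P_s)$. Count their $2N_s$ ends. A crossed chord $c$ contributes one end for $s$ in an interval of length $x_c$. The edge $e$ contributes $\mathbf 1_{s\ge z_e}$ if it is odd and $2-\mathbf 1_{s\ge z_e}$ if it is even, and likewise for $f$.

Integrate the displayed identity over $[-R,R]$ for large $R$. The left side gives $(1-\epsilon)R+b_I+b_{I'}$ and the right side gives $(1-\epsilon)R+\rho(e,f)$. ∎

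In particular $\rho(e,f)=0$ for adjacent edges.

A *crosscut* is a pair $\tau=\{e,f\}$ of nonadjacent edges of opposite parity. In this case $\rho_\tau=\rho(e,f)$ is the total weight of the chords crossed downwards on the way from the even edge to the odd edge. So $\rho_\tau\ge0$. By the proof of Lemma 3, it vanishes exactly when $N_s=1$ for all $s$.

The *short* crosscut at a corner $q$ is $\tau_q=\{e_{q-2},e_{q+1}\}$. Lemma 3 gives
$$\rho_{\tau_q}=\beta_{e_{q-1}}+\beta_{e_q}=\text{total weight of the chords ending at }q.\tag{3}$$
The other crosscuts are *long*. For $n\ge4$ there are $2n$ short crosscuts and $n(n-4)$ long ones.

We write $\beta^\Pi$ and $\rho^\Pi$ for the same functions defined on a polygon $\Pi$. Directly from the definition, near a point $x$ we have
$$\rho(e,f)=\sum_\Pi\rho^\Pi(\sigma,\sigma').\tag{4}$$
Here $\Pi$ runs over the cells of $x$ met by $[e,f]$, and $\sigma,\sigma'$ are the sides where the segment enters and leaves $\Pi$. Each term is a linear function of the mean height of $\Pi$ plus the corresponding function on $Y_{k_\Pi}$.

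## 4. A shortest closed geodesic

From now until the end of §6, **assume that $n$ is least such that $X_n$ is not CAT(1)**. Then $n\ge4$. By (1), the space $Y_n\setminus\{0\}$ is locally CAT(0), so $X_n$ is locally CAT(1). By (1), (4) and Lemmas 2 and 3, the functions $\beta_e$ and $\rho(e,f)$ are locally convex on $Y_n\setminus\{0\}$.

By a closed geodesic we mean a nonconstant closed local geodesic. There is a shortest one, $\gamma:\mathbb R/L\mathbb Z\to X_n$, and $L<2\pi$ [BH, II.4.16]. Bowditch [B, §3.1] proved that in a compact locally CAT(1) space, a closed geodesic cannot be contracted through loops of length less than $2\pi$, while every loop shorter than both $2\pi$ and every closed geodesic can. Consequently:

> **(★)** A loop homotopic to $\gamma$ through loops of length less than $2\pi$ has length at least $L$. If its length is $L$, it is a closed geodesic up to parametrization.

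### Collisions

The path $s\mapsto\gamma(t+s)/\cos s$, parametrized by $\tan s$, is a local geodesic of $Y_n$. Its components in the product (1) at $\gamma(t)$ are therefore constant-speed geodesics. So the mean heights of the cells of $\gamma(t)$ solve $f''+f=0$ near $t$. For small $s\ge0$, the $\Pi$-component of $\gamma(t\pm s)$ is $(\sin s)\,y^\pm$, where $0$ is the midpoint of $y^-$ and $y^+$ in $Y_{k_\Pi}$.

If $y^\pm\ne0$, we call $(t,\Pi)$ a *collision*. The chords of $y^-$ *die* there and the chords of $y^+$ are *born* there. Some dying chord crosses some newborn chord, since otherwise $y^-$ and $y^+$ would lie in one simplicial cone. Collisions are isolated in time, so there are finitely many.

A side $\sigma$ of $\Pi$ is *hit* in the collision if the number
$$\beta^\Pi_\sigma(y^-)+\beta^\Pi_\sigma(y^+),$$
which is nonnegative by convexity, is positive.

A *kink* of a function along $\gamma$ is a jump in its derivative. The kinks of $\beta_e$ are exactly the hits on the edge $e$. While a chord is present, its weight is minus the sum of the functions $\beta^\Pi_c$ of its two cells. So its weight can have a kink only when it is hit.

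Let $f$ be $\beta_e\circ\gamma$ or $\rho_\tau\circ\gamma$. It solves $f''+f=0$ except at kinks $t_i$, where the jumps $\kappa_i$ are positive. Thus for $t\ge a$,
$$f(t)=f(a)\cos(t-a)+f'(a+)\sin(t-a)+\sum_{a<t_i<t}\kappa_i\sin(t-t_i).\tag{5}$$

A *life* of a chord is a maximal time interval during which it is present.

**Lemma 4.** *For each crosscut $\tau$, the zero set $Z_\tau$ of $\rho_\tau\circ\gamma$ is empty or a closed arc, possibly a point, of length at most $L-\pi$. Moreover $L>\pi$, every life is shorter than $\pi$, and a chord is hit at least once in each life.*

*Proof.* Let $I,I'$ be as in Lemma 3. The partitions with only one block meeting both intervals form a copy of $NC_{|I|}\times NC_{|I'|}$. So the subcomplex $\{\rho_\tau=0\}$, with its length metric, is the CAT(0) cone $\mathbb R\times Y_{|I|}\times Y_{|I'|}$. Its unit sphere cannot contain the closed geodesic $\gamma$. Hence $\rho_\tau\circ\gamma$ is not identically zero.

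By (5), every maximal interval on which this function is positive has length at least $\pi$. Since $L<2\pi$, there is only one. This proves the first assertion.

While the chord $\{p,q\}$ is present, $\rho(e_p,e_q)=0$ by (4), because each cell is crossed between adjacent sides. So a life has length at most $L-\pi$, and $0<L-\pi<\pi$. A solution of $f''+f=0$ cannot be positive on so short an interval and vanish at both ends. Hence the weight has a kink during the life. ∎

**Lemma 5.** *Each edge $e$ is hit in every open arc of length $\pi$, and is hit at least three times in all.*

*Proof.* Rotating $\Delta_n$ by one step and negating the heights is an isometry that permutes the functions $\beta_e$. So we may assume $e$ is odd. Let $i,i'$ be its neighbours, and use $\psi,\nu,\lambda,\Phi$ for $I=\{i,i'\}$. Put $f=\lambda^{-1}\beta_e\circ\gamma$.

*Step 1: $f\ge-\cos(\pi-L/2)>-1$.* The angle $\theta=\arccos(-f)$ between $\psi\gamma$ and $\nu$ is $1$-Lipschitz. By (5), $f(t)+f(t+\pi)\ge0$. Therefore
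$$\pi\le\theta(t)+\theta(t+\pi)\le2\theta(t)+L-\pi,$$
which gives the bound. The same bound holds on every closed geodesic of length $L$.

*Step 2: let $\alpha$ be a closed arc of length in $(L-\pi,\pi]$ with no interior kink of $f$. Then $f<1$ on $\alpha$.*

Suppose $f(t_0)=1$ with $t_0\in\alpha$. Then $f=\cos(t-t_0)$ on $\alpha$, and $\psi\gamma(t_0)=-\nu$. So $\gamma(t_0)$ is the vertex of a partition $K$ into two intervals $A\ni i$ and $A'\ni i'$. These are separated by $e$ and another odd edge $e'$. We may assume $|A|\ge2$, so that $\tau=\{i,e'\}$ is a crosscut.

If $x$ is close to $\gamma(t_0)$, its filtration passes through $K$. Every partition in the filtration $\Phi_ux$ is then a refinement of $K$, or is obtained from one by joining $i$ to $i'$. Hence $\rho_\tau(\Phi_ux)=0$ for all $u\ge0$.

Take $t_1\in\alpha\setminus\{t_0\}$ close to $t_0$, and let $t$ move from $t_1$ away from $t_0$ within $\alpha$. The path
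$$t\longmapsto\frac{\sin(t_1-t_0)}{\sin(t-t_0)}\,\gamma(t)$$
avoids $0$, and $\beta_e/\lambda$ decreases along it at unit rate with respect to arclength. By (2), it also decreases at unit rate along $u\mapsto\Phi_u\gamma(t_1)$.

Two such paths cannot branch at a point other than $0$. If they did, take distinct points on them at the same small distance $\varepsilon$ from the branch point. Their midpoint is at distance less than $\varepsilon$ from it, by the CAT(0) inequality. By convexity, $\beta_e/\lambda$ has dropped there by at least $\varepsilon$, which is impossible for a $1$-Lipschitz function.

Hence $\rho_\tau\circ\gamma=0$ on $\alpha$, contrary to Lemma 4.

*Step 3: a Euclidean model.* We have $f^2+f'^2\le1$, since $\psi\gamma$ and its derivative are orthonormal. On an arc without kinks we can therefore write $f=-\langle\nu',g\rangle$, where $g$ is a unit-speed great circle in $S^2$ and $\nu'\in S^2$. By (2), for smooth functions $r>0$ and $u\ge0$, the curves
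$$\Phi_{u(t)}\big(r(t)\gamma(t)\big)\quad\text{and}\quad r(t)g(t)+u(t)\nu'$$
have the same norm and the same speed. If they avoid $0$, their radial projections to the unit spheres have the same length.

*Step 4: every open arc of length $\pi$ contains a kink.* Suppose $(0,\pi)$ does not. By Steps 1 and 2, $|f|<1$ on $[0,\pi]$, so $\nu'$ is not in the plane of $g$. Take $r=1$ and $u(t)=a\sin t$ with $a\ge0$. The model curve
$$\cos t\,g(0)+\sin t\,\big(g'(0)+a\nu'\big)$$
projects to half a great circle. So this deforms $\gamma|_{[0,\pi]}$, with fixed endpoints, through paths of length $\pi$. By (★), the resulting loops are closed geodesics of length $L$. But the value of $\beta_e/\lambda$ at $t=\pi/2$ tends to $-1$ as $a\to\infty$, contrary to Step 1.

*Step 5: there are at least three kinks.* Otherwise, by Step 4, there are exactly two, and they cut the circle into two arcs shorter than $\pi$. By Step 2, $f<1$ everywhere. On each arc choose $r$ so that $rg$ is the straight segment between the endpoints of $g$. Let $u$ be a constant increasing from $0$.

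The translated segments avoid $0$ because $f<1$. Each therefore projects to an arc shorter than $\pi$, and these lengths tend to $0$ as $u\to\infty$. This contradicts (★). ∎

## 5. Counting hits

Fix a collision $(t,\Pi)$. Call a crosscut of $\Pi$ *active* if its function $\rho^\Pi$ is positive at $y^-$ or at $y^+$. Call a corner of $\Pi$ *active* if it is an endpoint of a dying or newborn chord. By (3), a corner is active exactly when its short crosscut in $\Pi$ is active. By (3) and convexity, both corners of a hit side are active.

We next define the *feet* of a side of $\Pi$. An edge is its own single foot. A chord has two feet, namely the edges of $\Delta_n$ beyond the chord that share an endpoint with it. Feet have the same parity as their side.

A crosscut $\{e,f\}$ of $\Delta_n$ is *charged* to the collision if $e$ and $f$ are feet of the two sides of an active crosscut of $\Pi$.

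In that case $[e,f]$ crosses every other cell of $\gamma(t)$ that it meets between adjacent sides. So $\Pi$ is determined by $t$ and $\{e,f\}$. By (4), the function $\rho(e,f)\circ\gamma$ vanishes at $t$ but not identically near $t$. Thus $t$ is an endpoint of $Z_{\{e,f\}}$. By Lemma 4, **each crosscut is charged at most twice**.

Let $H$ be the number of edges of $\Delta_n$ hit in the collision. Let $S$ and $\Lambda$ be the numbers of short and long crosscuts of $\Delta_n$ charged to it.

**Lemma 6.** *Every collision satisfies $4H\le4S+\Lambda$. If equality holds, then one of the following holds.*

**(a)** *$\Pi$ is a hexagon, $S=0$, $H\ge1$, and at most two sides are hit.*

**(b)** *$\Pi$ is an octagon, two chords die and two are born, and these four chords have eight distinct endpoints. If $m$ sides of $\Pi$ are chords, then $H=8-m$ and $S=8-2m$.*

*Proof.* For a side $\sigma_i$, put $\chi_i=1$ if it is a chord and $\chi_i=0$ if it is an edge. It then has $1+\chi_i$ feet.

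*Hexagons.* One chord dies and a different one is born. Exactly two sides have both corners active, and they are opposite. Number the sides cyclically so that these are $\sigma_0$ and $\sigma_3$. Only they can be hit. The active crosscuts are $\{\sigma_1,\sigma_4\}$ and $\{\sigma_2,\sigma_5\}$, so
$$S+\Lambda=(1+\chi_1)(1+\chi_4)+(1+\chi_2)(1+\chi_5).$$

Let $j$ be the number of chords among the $2H$ sides adjacent to hit edges. Then $S+\Lambda\ge\max(2+j,2j)$. An active corner between two edges has its short crosscut charged, so $S\ge2H-j$.

- If $H=0$, the inequality is strict.
- If $H=1$, then $4S+\Lambda\ge3(2-j)+2+j\ge4$.
- If $H=2$, then $4S+\Lambda\ge3(4-j)+2j\ge8$.

In the last two cases equality forces $j=2H$ and $S=0$. This gives (a).

*Cells with $2k\ge8$ sides.* Distinct corners now have distinct short crosscuts in $\Pi$. At an active corner $q$, let $\sigma_{-2},\sigma_{-1},\sigma_1,\sigma_2$ be consecutive sides, with $q$ between $\sigma_{-1}$ and $\sigma_1$. The feet of the active crosscut $\{\sigma_{-2},\sigma_2\}$ contribute to $4S+\Lambda$ at least
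$$\omega_q+\chi_{-2}+\chi_2,\qquad \omega_q=\begin{cases}4&\text{if $\sigma_{-1}$ and $\sigma_1$ are both edges,}\\1&\text{otherwise.}\end{cases}\tag{6}$$

We distribute these terms among the hit edges. Let $e$ be a hit edge and $\sigma$ an adjacent side, meeting $e$ at $q$.

- If $\sigma$ is an edge, $e$ takes half of $\omega_q=4$.
- If $\sigma$ is a chord, $e$ takes $\omega_q=1$. It also takes the term $\chi_{\pm2}=1$ that $\sigma$ contributes at the other corner of $e$.

Each hit edge receives $4$ in total, and nothing is taken twice. This proves the inequality.

Suppose equality holds. Then no long crosscut of $\Pi$ is active, and every term of (6) is taken in full.

First, $k=4$. If $k\ge5$, take a newborn chord and number the sides of $\Pi$ on each side of it, starting from one endpoint. One of the two parts has at least five sides. Its fourth side and the second side of the other part form a long crosscut that crosses the chord downwards. This crosscut would be active.

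Since each $\omega_q$ is taken in full, at an active corner the two sides are not both chords, and each that is an edge is hit.

It follows that *an inactive corner cannot have two active neighbours*. The two sides at such a corner would not be hit, so both would be chords. A term $\chi_{\pm2}=1$ at a neighbouring corner would then not be taken.

Label the corners of the octagon by $\mathbb Z/8$. Up to symmetry, the dying and newborn chords include one of the crossing pairs $\{0,3\},\{2,5\}$ and $\{0,3\},\{1,4\}$. In the second case $2$ is active, so $\{2,5\}$ or $\{2,7\}$ also occurs, and we have a pair of the first kind. We may thus assume the first case, in which $0,\dots,5$ are all active.

If one of $6,7$ were inactive, both would be. The chords at $1,2,3$ would then be $\{1,4\},\{2,5\},\{0,3\}$. These cross pairwise, so they cannot lie in two dissections. Hence all eight corners are active.

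A dissection of an octagon has at most two chords, which gives the assertion about chords in (b). All edges of $\Pi$ are hit, so $H=8-m$. No two chord sides are adjacent, so $8-2m$ corners lie between two edges. Equality leaves no room for further charged short crosscuts, so $S=8-2m$. ∎

Now sum over all collisions. By Lemmas 5 and 6,
$$24n\ \le\ 4\sum H\ \le\ 4\sum S+\sum\Lambda\ \le\ 16n+2n(n-4).\tag{7}$$
Therefore $n\ge8$.

## 6. Eight strands

Suppose $n=8$. Then equality holds throughout (7). So $\sum H=48$ and $\sum S=32$, every crosscut is charged twice, and every collision is of type (a) or (b).

For a collision, let $E$ be the number of chords hit minus the number of chords born. Each life begins with one birth and contains a hit, so $\sum E\ge0$. On the other hand,
$$E\le0<\tfrac14(2H-3S)\ \text{ in type (a)},\qquad E\le m-2=\tfrac14(2H-3S)\ \text{ in type (b)},$$
and $\sum(2H-3S)=0$.

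So type (a) does not occur, every chord side of a collision is hit, and each life contains exactly one hit. Also $\sum(m-2)=0$ and $\sum(8-m)=48$. We obtain:

- **(P1)** There are exactly eight collisions, all of type (b).
- **(P2)** During each life, a chord is a side of the octagon of exactly one collision.

Every cell has a chord side, so by Lemma 4 no cell persists for all time. Each cell present between collision times was therefore created in a collision, and is a quadrilateral. At such times there are six chords, and $\gamma$ lies in the interior of a six-dimensional simplicial cone.

**Lemma 7.** *Every open arc longer than $\pi$ contains at least four collisions.*

*Proof.* Suppose not. Choose a closed subarc $\alpha$, longer than $\pi$, whose endpoints are not collision times.

Consider a time at which $j$ collisions occur. In the product (1), replace each colliding factor by the geodesic line through $y^-,0,y^+$. The result is a Euclidean space $F$ of dimension $6-j$ that contains $\gamma$ near this time. Just before this time, $F$ coincides near $\gamma$ with a linear subspace of codimension $j$ in the six-dimensional cone. The same holds just after. So a constant vector field tangent to $F$ can be continued across this time.

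Start with the four-dimensional space of vectors orthogonal to $\gamma$ and $\gamma'$ at the beginning of $\alpha$. Continuing along $\alpha$ imposes at most one linear condition per collision. Some unit vector $w$ therefore continues along all of $\alpha$, and it stays orthogonal to $\gamma$ and $\gamma'$.

For small $|u|$, the map
$$(t,u)\longmapsto\cos u\,\gamma(t)+\sin u\,w$$
sends a thin band around an equatorial arc of $S^2$ into $X_8$ and preserves lengths. An equatorial arc longer than $\pi$ can be shortened by an arbitrarily small smooth variation with fixed endpoints. This contradicts (★). ∎

Call a corner *free* at a given time if no chord ends there. By (3), the corner $q$ is free exactly on the arc $Z_q=Z_{\tau_q}$. Since $\tau_q$ is charged twice, this arc has two distinct endpoints, both collision times.

By (3) and Lemma 5, $\rho_{\tau_q}\circ\gamma$ has a kink in every open arc of length $\pi$. By (5), the complement of $Z_q$ is then strictly longer than $\pi$. Lemma 7 shows that each of the $16$ corners is free at no more than four collisions.

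At each of the eight collisions there are at most four chords, so at least eight corners are free. Since $16\cdot4=8\cdot8$, both bounds are attained. In particular no two collisions are simultaneous. Label their times by $\mathbb Z/8$ in cyclic order. We have shown:

- **(P3)** Each $Z_q$ has the form $[a,a+3]$.
- **(P4)** At a collision time, at most one chord ends at each corner.

Now follow a corner $q$ through the interval $(a,a+5)$ on which it is not free. At a collision whose octagon contains $q$, exactly one chord at $q$ is born or dies. At other times the chords at $q$ do not change.

A first chord at $q$ is born at $a$. Its life is shorter than $\pi$, so a second chord at $q$ is born, at some collision $h$, while the first is present. The first chord is then a side of the octagon of $h$.

By (P4), one of the two chords dies at $h+1$, and the other is a side of that octagon. By (P2), it is the first that dies. Again by (P2), no further chord at $q$ is born during the life of the second. So:

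- the *first chord* at $q$ lives on $(a,h+1)$ and is a side at collision $h$;
- the *second chord* at $q$ lives on $(h,a+5)$ and is a side at collision $h+1$.

Every dissection of $\Delta_8$ into quadrilaterals contains a chord of the form $c=\{p,p+3\}$. Fix such a chord on $\gamma$. The corner $p+1$ is free throughout the life of $c$. At the birth of $c$ it is a corner of the octagon, so by (b) it is the endpoint of a dying chord. At the death of $c$ it is likewise the endpoint of a newborn chord. Hence the closure of the life of $c$ is $Z_{p+1}$. By (P3), we may label the collisions so that
$$Z_{p+1}=[0,3].$$

The chord $c$ is a side at collision $1$ or $2$. Reversing time if necessary, we may assume it is at $2$. Then $c$ is the first chord at both $p$ and $p+3$, with $a=0$ and $h=2$.

The second chords $d,d'$ at these corners are distinct, since only $c$ joins the two corners. So $d,d'$ are the two chords born at collision $2$, and they are also the two chords that die at collision $5$.

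Just after collision $2$, the four endpoints of $d,d'$ span the middle quadrilateral of the octagon, and $c$ is a side of this quadrilateral. By (b), the same four endpoints span a cell just before collision $5$. So $c$ is present, and $p+1$ is free, between collisions $4$ and $5$. This contradicts $Z_{p+1}=[0,3]$.

Hence $n\ge9$. With the reduction of [BM] recalled in §1, this proves Theorem A. ∎

## 7. Proof of Proposition B

Suppose $\mathrm{Mod}(S_{0,m})$ acts properly and cocompactly on a proper CAT(0) space, and put $k=m-4\ge1$. By the flat torus theorem, commuting elements $g,h$ have translation vectors with an inner product $\langle g,h\rangle$. It is invariant under simultaneous conjugation, and $\langle g,\cdot\rangle$ is a homomorphism on the centralizer of $g$ [BH, II.6.8, II.7.1].

Let $\sigma_1,\dots,\sigma_{m-1}$ now denote the standard half twists. Put
$$T=(\sigma_1\sigma_2)^3,\qquad T'=(\sigma_2\sigma_3)^3,\qquad U=(\sigma_1\sigma_2\sigma_3)^4.$$
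Viewing each of the Dehn twists $\sigma_1^2,T,U$ from the other side of its curve gives
$$\sigma_1^2=(\sigma_3\cdots\sigma_{m-1})^{k+2},\qquad T=(\sigma_4\cdots\sigma_{m-1})^{k+1},\qquad U=(\sigma_5\cdots\sigma_{m-1})^{k}.$$

The $\sigma_i$ with $i\ge3$ are conjugate in the centralizer of $\sigma_1$. So the numbers $\langle\sigma_1,\sigma_i\rangle$ for $i\ge3$ are equal, and they are positive by the first relation. Rescale to make them $1$. Then
$$\langle\sigma_1,\sigma_1\rangle=\tfrac12(k+2)(k+1),\qquad \langle\sigma_1,T\rangle=k(k+1)=\tfrac16\langle T,T\rangle,$$
$$\langle\sigma_1,U\rangle=k(k-1)=\tfrac1{12}\langle U,U\rangle.$$

Let $A\cong\mathbb Z^{k-1}$ be generated by $U$ and the twists about a pants decomposition of the side of its curve that contains the last $k$ punctures. (For $k=1$, both $U$ and $A$ are trivial.) Write $\mathrm{Min}(A)=V\times\mathbb R^{k-1}$.

The elements $\sigma_1,\sigma_2,\sigma_3$ are conjugate in the centralizer of $A$, so each translates the Euclidean factor by one twelfth of the vector of $U$. Subtracting these components, the inner products on $V$ are
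$$\langle\sigma_1,\sigma_1\rangle=\tfrac{(5k+4)(k+3)}{12},\qquad\langle\sigma_1,\sigma_3\rangle=\tfrac{(4-k)(k+3)}{12},\qquad\langle\sigma_1,T\rangle=\tfrac{k(k+3)}2=\tfrac16\langle T,T\rangle.$$

Consecutive elements of the cyclic list $\sigma_1,\sigma_3,T',\sigma_2,T$ commute and translate a flat plane in $V$. The boundaries of these planes join the five attracting points into a pentagon in $\partial V$. One side has length $\theta$ and four have length $\theta'<\pi/2$, where
$$\cos\theta=\frac{4-k}{5k+4},\qquad\cos^2\theta'=\frac{k}{5k+4}.$$
Since $(2k+4)(5k+4)>(3k+4)^2$, we have $\cos(\theta/2)>\cos(\pi-2\theta')$. So the pentagon has length $\theta+4\theta'<2\pi$.

We claim that the pentagon is a local geodesic for the angular metric. Let $g$ be one of the five elements, and write its minimal set in $V$ as $W\times\mathbb R$. Let $A_g$ be the group generated by $A$ and $g$. The centralizer of $A_g$, modulo $A_g$, acts properly and cocompactly on $W$. This follows from the flat torus theorem and repeated use of Ruane's theorem that the centralizer of an element acts cocompactly on its minimal set [R].

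This quotient is commensurable with $\mathrm{Mod}(S_{0,4})$, so it is virtually free. Hence $W$ is Gromov hyperbolic, and distinct points of $\partial W$ are at angle $\pi$. The two neighbours of $g$ twist about distinct curves of the four-holed sphere, so they have distinct attracting points in $\partial W$. The two sides of the pentagon at $g$ therefore follow distinct meridians of the suspension $\partial(W\times\mathbb R)$ and meet at angle $\pi$. Since $W\times\mathbb R$ is convex in $V$, the claim follows.

But $\partial V$ is CAT(1) in the angular metric [BH, II.9.13], so it has no closed geodesic shorter than $2\pi$. This contradiction proves Proposition B. ∎
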